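# A computational dichotomy for structured sparsity with application to grouped multivariate responses

Claude

*Autonomous unpublished manuscript*

**Summary.** Regression models for related outcomes borrow strength by assuming that the coefficients satisfy most of a known list of linear relations, such as the vanishing of a group of effects or the equality of two effects. We determine which kinds of relations can be fully exploited in polynomial time. Fix any finite collection of relation types. If each is defined by equations in at most two coefficients, one polynomial-time estimator attains the minimax risk of every model built from them, up to a constant factor and one additive logarithm. If even one is not, then under the Exponential Time Hypothesis every polynomial-time estimator has risk of order at least $D^{1/3}$ on some models with $D$ coefficients whose minimax risk is at most 2. The lower bound places no restriction on the form of the estimate. Zero groups and pairwise fusion, with rescaling allowed, thus exhaust the tractable relation types. The positive result extends to high-dimensional multivariate regression without a distributional model for the errors. At the price of one logarithmic factor, it also covers overlapping groups of any size.

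## 1 Introduction

Clinical instruments often report many related scores. The WeeFIM measure of pediatric function has 18 components in three domains, and predicting them from several hundred billing codes requires more coefficients than there are patients. Huling, Lundine and Leonard [1] meet this difficulty with two kinds of structure. Effects may vanish over overlapping groups of responses [2], and effects on related responses may be equal [3]. For fixed dimension, they prove that an adaptively penalized estimator behaves asymptotically as if the true pattern were known.

The aim behind such methods is to extract the full statistical value of known relationships at a feasible computational cost. Zeros and equalities are not the only relationships available. One item may be a rescaled version of another, a total may be the sum of its parts, or an effect may be linear across visits. The generalized lasso [4] and the cosparse model [5] can express all of these, and exhaustive model selection [6] treats them all alike. The question is when a fast method can do as well as exhaustive search.

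There are partial answers. Polynomial-time estimators are known for piecewise constant signals on graphs [7, 8]. Their bounds are minimax for graphs of bounded average degree and for special edge weights. Guarantees of the same kind for general linear relations have assumed access to a near-optimal projection onto the model [9]. Exact projection is NP-hard [10], but this does not rule out accurate estimation, because a good estimate need not lie in the model.

We classify all finite collections of linear relation types. The dividing line is whether the relations can be written with two coefficients per equation. On the tractable side, a short list of tree-like submodels is enough to attain the minimax risk of every instance. On the other side, a single relation type can perform arithmetic, and estimating a signal on a known but implicitly described line becomes computationally hard.

Section 2 defines the models and the estimator and states the results. Section 3 gives examples for grouped outcomes, and Section 4 discusses what remains open. Proofs are in Appendix A.

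## 2 Structured Sparsity for Multivariate Responses

### 2.1 The Skeleton Method

Consider the multivariate linear model
$$Y=X\beta^0+\epsilon, \tag{1}$$
where $X$ is $N\times p$ and $\beta^0$ is $p\times K$. We identify coefficient matrices with vectors in $\mathbb R^D$, where $D=pK$, and write $\|\cdot\|$ for the Euclidean norm. With an orthonormal design, the problem reduces to
$$y=\beta^0+\xi. \tag{2}$$
In (2) we assume only that $\mathbb E\exp\langle v,\xi\rangle\le\exp(\sigma^2\|v\|^2/2)$ for all $v$. The least squares estimate has this form under any full-rank design with sub-Gaussian errors. For $T\subseteq\mathbb R^D$, define
$$\mathcal R(T)=\inf_{\hat\beta}\sup_{\beta^0\in T}\mathbb E\|\hat\beta-\beta^0\|^2,\qquad \xi\sim \mathcal N(0,I).$$
The infimum is over all estimators, whatever their running time. Our classes are cones, so the Gaussian minimax risk at noise level $\sigma$ is $\sigma^2\mathcal R(T)$.

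A **template** is a linear subspace $R\subseteq\mathbb R^r$ defined by rational equations. It is **pairwise** if it can be defined by equations that each involve at most two variables. A **language** $\Gamma$ is a finite set of templates, and it is pairwise if all its members are.

A **$\Gamma$-structure** is a list of constraints $(R_j,I_j,w_j)$. Here $R_j\in\Gamma$, $I_j$ is a tuple of coordinates (repetitions allowed), and $w_j$ is a positive integer weight. The cost of $\beta$ and the class with budget $s$ are
$$\operatorname{cost}(\beta)=\sum_j w_j\mathbf 1\{\beta_{I_j}\notin R_j\},\qquad T(s)=\{\beta:\operatorname{cost}(\beta)\le s\}.$$
These are the sparsity classes that generalized lasso and group lasso penalties are designed for. The penalties of [1] correspond to the templates $\{x_1=\dots=x_r=0\}$ and $\{x_1=x_2\}$.

Now let $\Gamma$ be pairwise, with largest arity $r$. Replace each constraint by at most $r$ defining equations in one or two variables. Discard trivial equations and merge proportional ones, adding their weights. This gives a set $\mathcal E$ of $m=O(D^2)$ equations, viewed as linear functionals, with weights $w_e$. The function $u(\beta)=\sum_e w_e\mathbf 1\{e(\beta)\ne0\}$ is subadditive and satisfies
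$$\operatorname{cost}(\beta)\le u(\beta)\le r\operatorname{cost}(\beta). \tag{3}$$

A **skeleton** is a linearly independent set $B$ of equations in one or two variables, together with integer code lengths $1\le\ell_e\le1+\lceil\log D\rceil$. For $V\subseteq B$, let $S_V$ be the solution space of $B\setminus V$. Section 2.2 constructs a list of $J$ skeletons. For each of them, set
$$\operatorname{pen}(B,V)=\Big\lceil\log(3DJ)+D-|B|+\sum_{e\in B}\exp(1-\ell_e)\Big\rceil+\sum_{e\in V}\ell_e .$$
Write $\operatorname{pen}_B(\beta)$ for its value when $V$ is the set of equations of $B$ violated by $\beta$. Put $\operatorname{pen}(\beta)=\min_B\operatorname{pen}_B(\beta)$.

In model (2), our estimator $\hat\beta$ minimizes
$$\|y-\beta\|^2+8\sigma^2\operatorname{pen}(\beta) \tag{4}$$
to within $8\sigma^2$. It does not use the budget $s$.

### 2.2 Implementation Details

The skeletons come from the linear matroid on $\mathcal E$. We use the following known result, writing $\pi(F)=\sum_{e\in F}\pi_e$.

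**Fact 1** ([11, 12]). *One can compute in polynomial time a probability distribution on at most $m+1$ bases of $\mathcal E$ whose inclusion probabilities $\pi_e$ are positive and have the following property. With $\kappa_e=w_e/\pi_e$ and $\mathcal E_\kappa=\{e:\kappa_e>\kappa\}$,*
$$\pi(\mathcal E_\kappa)=\operatorname{rank}(\mathcal E_\kappa)\qquad\text{for all }\kappa\ge0. \tag{5}$$

The vector $\pi$ minimizes $\sum_e\pi_e^2/w_e$ over the base polytope. Every $F\subseteq\mathcal E$ satisfies $\pi(F)\le\operatorname{rank}(F)$. By (5), each basis in the support of the distribution contains a basis of $\mathcal E_\kappa$.

A set of equations defines a graph on the coordinates, with an edge for each two-variable equation. On a connected component, the solutions form either $\{0\}$ or a line spanned by a vector with no zero entry. We call the component **rigid** in the first case and **free** in the second.

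For each basis $B_0$ in the support, the list contains two kinds of skeleton.

1. The set $B_0$, with $\ell_e=1+\min\{\lfloor\tau\kappa_e\rfloor,\lceil\log D\rceil\}$, for every $\tau\ge0$.
2. For every $\kappa\ge0$, the set $B_0\cap\mathcal E_\kappa$ together with one equation $\beta_i=0$ in each free component of $\mathcal E_\kappa$, with all code lengths equal to $1+\lceil\log D\rceil$.

There are at most $1+m\lceil\log D\rceil$ distinct vectors $\ell$ of the first kind and at most $m+1$ distinct sets $\mathcal E_\kappa$. The list is therefore computable in polynomial time, and $J=O(D^5)$.

### 2.3 Computation via Dynamic Programming

We measure running time in the bit length of the input, with observations given to polynomial precision. An estimator may output any vector in $\mathbb R^D$.

**Lemma 1.** *Given a skeleton $B$, a vector $z$ and $\lambda>0$, the function $\|z-\beta\|^2+\lambda\operatorname{pen}_B(\beta)$ can be minimized to within $\lambda$ in polynomial time.*

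Applying Lemma 1 to each skeleton computes (4).

For model (1), let $b$, $\mu$ and $\sigma$ be as in conditions (D.1) and (D.2) below. Let $C_0$ be the constant fixed in Appendix A.4, which depends only on $b$. Define
$$\lambda_\infty=\frac{10^4C_0\sigma^2}{\mu^2N},\qquad \eta(a)=C_0\Big(\sqrt{\bar a/N}+\bar a/N\Big),\quad \bar a=\min\{a,\;p+\log 3D\}.$$
For each skeleton $B$, start from $\beta_0=0$ and any $\lambda_0\ge\max\{\|\beta^0\|^2,\lambda_\infty\}$, and repeat the following steps until $\lambda_t=\lambda_\infty$:

- Form $z_t=\beta_t+X^\top(Y-X\beta_t)/N$.
- Obtain $\beta_{t+1}$ from Lemma 1 with $z=z_t$ and $\lambda=\lambda_t$.
- Set $\lambda_{t+1}=\max\{(1-\mu/4)\lambda_t,\lambda_\infty\}$.

Keep the outputs with $\eta(\operatorname{pen}_B(\beta))\le\mu/2$. Among them, let $\tilde\beta$ minimize $\|Y-X\beta\|^2/N+\lambda_\infty\operatorname{pen}_B(\beta)$, and set $\tilde\beta=0$ if none is kept. The number of iterations depends only logarithmically on $\lambda_0/\lambda_\infty$.

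### 2.4 Connections with existing literature

The closest positive results concern the single template $\{x_1=x_2\}$. Fan and Guan [7] attain the minimax rate up to the average degree of the graph. They attain it up to a constant when the class is weighted by a point of the spanning tree polytope. They also show that the convex fused lasso can miss the rate by a polynomial factor. Xu, Fan and Negahban [8] obtain error of order $s\log(1+D/s)/N$ in regression on any graph, a bound that does not reflect the connectivity of the graph. Our bounds match the minimax risk of the given structure, for arbitrary weights and all pairwise templates.

Several ingredients of the estimator are borrowed. Random spanning trees were used for inference in [13], and weighting edges by inverse strength goes back to [14]. The penalty is of Birgé–Massart type [6], and discretized tree recursions appear in [8]. The regression algorithm uses the relaxed sparsity of [15] and a decreasing penalty as in [16].

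Among negative results, those of [10] concern projections, and those of [17] concern estimators with sparse output. Ma and Wu [18] allow arbitrary outputs, for one model and under the planted clique conjecture. Our lower bound allows arbitrary outputs, rests on a worst-case assumption, and covers every non-pairwise template.

Our reduction adapts the Vandermonde encoding of subset sum due to Khachiyan [19] and Vardy [20]. Its cryptographic variant follows the approach of [21]. The form of the classification is modelled on Schaefer's theorem [22]. A boundary between two and three variables per equation is also known in parameterized optimization [23].

### 2.5 Statistical and Computational Properties

The randomized Exponential Time Hypothesis (ETH) states that, for some $\delta>0$, no bounded-error randomized algorithm decides 3-SAT on $n$ variables in time $O(2^{\delta n})$. Below, $c$ and $C$ denote positive constants that may depend on $\Gamma$ but not on the structure, the budget or $D$.

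**Theorem 1 (dichotomy).** *Let $\Gamma$ be a language, and consider model (2).*

*(a) If $\Gamma$ is pairwise, the polynomial-time estimator (4) satisfies, for every $\Gamma$-structure and every $s\ge0$,*
$$\sup_{\beta^0\in T(s)}\mathbb E\|\hat\beta-\beta^0\|^2\le C\sigma^2\{\mathcal R(T(s))+\log 3D\}.$$

*(b) If $\Gamma$ is not pairwise and ETH holds, there is $c>0$ with the following property. For every randomized polynomial-time estimator, there are $\Gamma$-structures and budgets with $D$ arbitrarily large such that, under standard Gaussian noise,*
$$\mathcal R(T(s))\le2\qquad\text{but}\qquad\sup_{\beta^0\in T(s)}\mathbb E\|\hat\beta-\beta^0\|^2\ge cD^{1/3}.$$

In part (b) the estimator is given both the structure and $s$. The bound applies to every penalized estimator that can be computed in polynomial time, whatever its weights or tuning.

The next theorem identifies the rate in part (a). Let $\Lambda(T)$ be the largest value of $k\{1+\log(q/k)\}$ over $1\le k\le q$ for which there are $q$ nonzero vectors with disjoint supports such that $T$ contains the span of any $k$ of them. Set $\Lambda(T)=0$ if there is no such pair. Thus $\Lambda(T)$ is the rate of the hardest ordinary sparse problem contained in $T$.

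To handle large groups, call a nonempty set $T$ **hereditary** if
$$\beta\in T,\quad \operatorname{supp}\beta'\subseteq\operatorname{supp}\beta,\quad \operatorname{cost}(\beta')\le\operatorname{cost}(\beta)\quad\Longrightarrow\quad\beta'\in T .$$
For any family $\mathcal G$ of groups, of any sizes and overlaps, and any weights $v_G\ge0$, the doubly structured class
$$\Big\{\beta:\ \sum_{G\in\mathcal G}v_G\mathbf 1\{\beta_G\ne0\}\le s_1,\ \operatorname{cost}(\beta)\le s_2\Big\} \tag{6}$$
is hereditary. Let $d(T)$ be the largest dimension of a subspace contained in $T$.

**Theorem 2.** *Let $\Gamma$ be pairwise, and fix a $\Gamma$-structure.*

*(a) For every $\beta^0\in\mathbb R^D$,*
$$\mathbb E\|\hat\beta-\beta^0\|^2\le\inf_\beta\{2\|\beta-\beta^0\|^2+32\sigma^2\operatorname{pen}(\beta)\}.$$

*(b) For every $s\ge0$, we have $\mathcal R(T(s))\ge c\Lambda(T(s))$, and*
$$\operatorname{pen}(\beta)\le C\{\Lambda(T(s))+\log 3D\}\qquad\text{for all }\beta\in T(2s).$$

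*(c) For every hereditary $T$, we have $\mathcal R(T)\ge d(T)$, and*
$$\operatorname{pen}(\beta)\le C\{d(T)+1\}\log 3D\qquad\text{for all }\beta\in T.$$

Theorem 1(a) follows from parts (a) and (b). The factor 2 in part (b) accommodates separate budgets for groups of bounded size and for fusion. After the weights are rescaled so that both budgets equal $s$, the class lies between $T(s)$ and $T(2s)$.

Part (c) shows that $\hat\beta$ is minimax over (6) up to one logarithmic factor, although it is not told the groups. Overlapping zero groups can therefore save at most a logarithm beyond what the pairwise relations already provide.

For model (1), we use two conditions.

(D.1) The rows $x_i$ of $X$ are i.i.d., with $\mathbb E\exp\langle v,x_i\rangle\le\exp(b^2\|v\|^2/2)$ for all $v$. Their covariance $Q$ satisfies $\mu I\preceq Q\preceq I$ for some $\mu>0$.

(D.2) The error matrix $\epsilon$ is independent of $X$, and $\|\epsilon\|_{\rm op}^2\le N\sigma^2$.

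**Theorem 3.** *Let $\Gamma$ be pairwise, and assume (D.1) and (D.2). There is a constant $C'$, depending only on $b$ and $\mu$, such that if*
$$N\ge C'\min\{\operatorname{pen}(\beta^0),\;p+\log 3D\},$$
*then with probability at least $1-1/D$,*
$$\|\tilde\beta-\beta^0\|^2\le C'\sigma^2\operatorname{pen}(\beta^0)/N .$$
*Conversely, under (D.1) and i.i.d. $\mathcal N(0,\sigma^2)$ errors, every estimator has, for some $\beta^0\in T(s)$, squared error at least $c\sigma^2\Lambda(T(s))/N$ with probability at least $c$.*

Condition (D.2) allows arbitrary dependence among the errors. For fixed $K$ and i.i.d. centred errors with finite covariance $\Sigma$, it holds with probability tending to one whenever $\sigma^2>\|\Sigma\|_{\rm op}$. For Gaussian errors and $K\le N$, it holds with high probability after $\sigma$ is multiplied by 3. By Theorem 2(b), the upper and lower bounds then agree up to a constant and the additive term $\sigma^2\log(3D)/N$.

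The last theorem addresses two possible escapes from Theorem 1(b). One is unlimited preprocessing of the structure. The other is to compete only with the minimax risk at a larger budget.

**Theorem 4.** *Let $\Gamma$ be non-pairwise, and let the noise in (2) be standard Gaussian.*

*(a) Suppose there are one-way functions secure against polynomial-size circuits. For each $\varepsilon>0$, there is a sequence of $\Gamma$-structures and budgets with $D\to\infty$ and $\mathcal R(T(s))\le D^\varepsilon$ on which every family of polynomial-size circuits eventually has worst-case risk at least $D^{1/3-\varepsilon}$.*

*(b) Given an integer matrix $A$ with $p'$ columns, a sparsity $s\ge1$ and an integer $M_0$, one can construct in polynomial time a $\Gamma$-structure with $\mathcal R(T(s'))\le Cs'\log 3p'$ for all $s'\ge1$ and with the following property. Any polynomial-time estimator with risk at most $\rho$ on $T(s)$ yields a polynomial-time estimator of $A\theta$, from an observation distributed as $\mathcal N(A\theta,I)$, whose risk is at most $\rho+1$ for all $s$-sparse $\theta$ with $\|\theta\|\le M_0$.*

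By part (b), matching $\mathcal R(T(Cs))$ on $T(s)$ would give the fast rate $s\log p'$ for sparse regression with every design in polynomial time. This is conditionally impossible for estimators with sparse output [17].

## 3 Examples for Grouped Outcome Scores

The table classifies some relationships among effects.

| Relationship | Template | Pairwise |
|---|---|---|
| No effect on a domain | $x_1=\dots=x_r=0$ | yes |
| Common effect within a domain | $x_1=\dots=x_r$ | yes |
| Reverse-coded or rescaled item | $x_1=ax_2$ | yes |
| Two predictors share several effects | $x_1=x_2,\ x_3=x_4$ | yes |
| A total equals the sum of its parts | $x_1+x_2=x_3$ | no |
| Linear trend | $x_1-2x_2+x_3=0$ | no |
| No predictor-by-response interaction | $x_1-x_2-x_3+x_4=0$ | no |

For an explicit rate, fuse all pairs of responses for each predictor with unit weights, and take $K-1\le s\le pK(K-1)/2$. The class $T(s)$ contains all row-wise constant matrices and all $\lfloor s/(K-1)\rfloor$-sparse matrices. Conversely, each of its members differs from a row-wise constant matrix in at most $2s/K$ entries. Hence
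$$\mathcal R(T(s))\asymp p+\frac sK\log\frac{pK^2}{s}.$$
This can be smaller than the graph-independent bound $s\log(1+D/s)$ by a factor of order $K$. The same estimator (4) remains optimal, in the sense of Theorem 1(a), when arbitrary signed or rescaled links among responses and predictors are added.

Theorem 1(b) is a worst-case statement about how templates may overlap. If $K$ is small and every constraint stays within one row, the patterns can be enumerated row by row. The dichotomy matters when there are many responses, or when constraints connect many predictors.

## 4 Discussion

Under ETH, the two kinds of structure used in [1] are, up to rescaling and conjunction, the only linear templates that can always be exploited optimally in polynomial time. Any other template can encode computation. The upper bounds hold unconditionally.

Several questions remain. We have not shown that the exponent $1/3$ is sharp, nor that the logarithms in Theorems 1(a) and 2(c) are necessary. Theorem 1(b) concerns the exact budget; for inflated budgets we prove only the reduction in Theorem 4(b). Theorem 3 does not cover the regime in which both $p$ and $\operatorname{pen}(\beta^0)$ exceed $N$, which can occur with very many responses. The algorithms are polynomial, but we have not optimized them or tested them numerically.

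## Appendix A Proofs

### A.1 Proof of Lemma 1

Let $\beta^*$ be an exact minimizer and $V^*$ its violated set. Then $\beta^*$ is the orthogonal projection of $z$ onto $S_{V^*}$. Comparison with $\beta=z$ gives $\|z-\beta^*\|^2\le\lambda M$, where $M=\sum_{e\in B}\ell_e$.

The components of $B$ can be treated separately. By independence, a component with $v$ coordinates has at most $v$ equations. It is therefore a tree or has exactly one cycle, where a one-variable equation counts as a cycle of length one.

The equations on a cycle are independent and as numerous as its coordinates. So every $\beta$ either violates one of them or vanishes on the cycle. We try each possibility. Either we delete one cycle equation and charge its price, or we force the cycle coordinates to zero and delete one cycle equation without charge. In each case a tree remains.

On this tree, choose a solution $g$ with no zero entries and write $\beta_i=g_i\phi_i$. The equations become $\phi_i=\phi_j$. Take a rational $\delta$ between $\frac12\sqrt{\lambda/D}$ and $\sqrt{\lambda/D}$. Restrict the labels $\phi_i$ to the set consisting of $0$ and all numbers $j\delta/g_l$, where $l$ is a coordinate of the tree, $j\in\mathbb Z$ and $|j\delta-z_l|\le\sqrt{\lambda M}+\delta$. This set has polynomial size. The restricted problem is solved exactly by the usual leaf-to-root recursion, which stores the best cost of each subtree for each label of its root.

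It remains to bound the discretization error. On each component of $B\setminus V^*$ where $\beta^*$ is nonzero, choose $l$ maximizing $|g_l|$, and round the common label so that $g_l\phi_l\in\delta\mathbb Z$. The resulting vector has admissible labels, lies in $S_{V^*}$, and differs from $\beta^*$ by at most $\delta$ in each coordinate. By Pythagoras' theorem, the objective increases by at most $D\delta^2\le\lambda$. ∎

### A.2 Proof of Theorem 2(a) and the minimax lower bounds

Since $\dim S_V=D-|B|+|V|$, we have $\dim S_V\le\operatorname{pen}(B,V)$. Also
$$\sum_{V\subseteq B}\exp\Big(|V|-\sum_{e\in V}\ell_e\Big)=\prod_{e\in B}\{1+\exp(1-\ell_e)\}\le\exp\Big\{\sum_{e\in B}\exp(1-\ell_e)\Big\}.$$
Summing over the $J$ skeletons gives
$$\sum_{B,V}\exp\{\dim S_V-\operatorname{pen}(B,V)\}\le\frac1{3D}. \tag{7}$$

For a subspace $U$ with orthogonal projection $P_U$, and an independent standard Gaussian vector $g$,
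$$\mathbb E\exp\frac{\|P_U\xi\|^2}{4\sigma^2}=\mathbb E\exp\frac{\langle P_Ug,\xi\rangle}{\sqrt2\sigma}\le\mathbb E\exp\frac{\|P_Ug\|^2}{4}=2^{\dim U/2}. \tag{8}$$
Put $U_{B,V}=S_V+\mathbb R\beta^0$ and
$$\Omega=\max_{B,V}\Big\{\frac{\|P_{U_{B,V}}\xi\|^2}{4\sigma^2}-\operatorname{pen}(B,V)\Big\}.$$
By (7) and (8), $\mathbb E\exp\Omega\le1$, so $\mathbb E\Omega\le0$.

Let $\Delta=\hat\beta-\beta^0$. For any fixed $\beta$, near-optimality in (4) gives
$$\|\Delta\|^2\le\|\beta-\beta^0\|^2+2\langle\xi,\Delta\rangle-2\langle\xi,\beta-\beta^0\rangle+8\sigma^2\{\operatorname{pen}(\beta)+1-\operatorname{pen}(\hat\beta)\}.$$
Moreover,
$$2\langle\xi,\Delta\rangle\le\tfrac12\|\Delta\|^2+8\sigma^2\{\Omega+\operatorname{pen}(\hat\beta)\}.$$
Taking expectations and using $\operatorname{pen}(\beta)\ge1$ proves Theorem 2(a). The same argument shows that
$$\mathcal R(T)\le C(d+\log M)\quad\text{if $T$ lies in a union of $M$ subspaces of dimension at most $d$, with $d\ge1$.} \tag{9}$$

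For the lower bounds we use the standard sparse minimax bound, which follows from the Varshamov–Gilbert construction and Fano's inequality (see [24]). Suppose a family of distributions is indexed by the $k$-sparse vectors of $\mathbb R^q$, and its Kullback–Leibler divergences are at most $\|\theta-\theta'\|^2/(2\nu^2)$. Then every estimator has, for some $\theta$, squared error at least $c\nu^2k\{1+\log(q/k)\}$ with probability at least $c$.

Normalize the $q$ disjointly supported vectors in the definition of $\Lambda$, so that they are orthonormal. The divergence condition holds with $\nu^2=1$ in the Gaussian model (2), and with $\nu^2=\sigma^2/N$ in (1), since $Q\preceq I$. This proves the lower bounds in Theorems 2(b) and 3. Finally, $\mathcal R(T)\ge d(T)$, because the minimax risk on a subspace equals its dimension. ∎

### A.3 Proof of Theorem 2(b) and (c)

**Part (b).** Costs are integers, so the case $s=0$ follows from the case $s=1/2$. Assume $s>0$, and put $H=\Lambda(T(s))+\log 3D$.

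The solution space of $\mathcal E_\kappa$ has a basis of disjointly supported vectors $f_{\mathcal C}$, one for each free component $\mathcal C$. Their number is $q_\kappa=D-\operatorname{rank}\mathcal E_\kappa$. By (5),
$$n(\kappa):=\sum_{e:\kappa_e\le\kappa}\pi_e=\operatorname{rank}\mathcal E-\operatorname{rank}\mathcal E_\kappa\le q_\kappa .$$
We claim that
$$q_\kappa\le2H\exp(8H\kappa/s)\qquad\text{for all }\kappa>0. \tag{10}$$

For $\kappa>s/4$, this holds because $q_\kappa\le D\le\exp H$. Suppose then that $\kappa\le s/4$. An equation violated by some $f_{\mathcal C}$ lies outside $\mathcal E_\kappa$, and it is violated by at most two of these vectors. Therefore
$$\sum_{\mathcal C}u(f_{\mathcal C})\le2\sum_{e:\kappa_e\le\kappa}\kappa_e\pi_e\le2\kappa q_\kappa .$$
So $q\ge q_\kappa/2$ of the vectors satisfy $u(f_{\mathcal C})\le4\kappa$. By (3) and subadditivity, $T(s)$ contains the span of any $k$ or fewer of these, where
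$$k=\lfloor s/(4\kappa)\rfloor\ge s/(8\kappa).$$
If $q\le k$, the definition of $\Lambda$ gives $q\le H$. Otherwise it gives $k\le H$ and $\log(q/k)\le H/k\le8H\kappa/s$. Both cases imply (10).

Take $\tau=16H/s$. By (10),
$$\sum_e\pi_e\exp(-\tau\kappa_e)=\int_0^\infty\tau\exp(-\tau\kappa)\,n(\kappa)\,d\kappa\le4H. \tag{11}$$
Draw $B$ from the distribution in Fact 1, and give it the code lengths of the first kind for this $\tau$. The solution space of $\mathcal E$ lies in $T(s)$ and has a disjointly supported basis, so $D-|B|\le H$. By (11),
$$\mathbb E\sum_{e\in B}\exp(1-\ell_e)\le\sum_e\pi_e\{\exp(1-\tau\kappa_e)+1/D\}\le11H+1 .$$

Let $\beta\in T(2s)$, and let $V\subseteq\mathcal E$ be the set of equations it violates. Using $1\le a+\exp(-a)$, $\pi_e\kappa_e=w_e$ and (3),
$$\mathbb E\sum_{e\in B\cap V}\ell_e\le\sum_{e\in V}\pi_e\{2\tau\kappa_e+\exp(-\tau\kappa_e)\}\le2\tau u(\beta)+4H\le(64r+4)H .$$
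Since $\log(3DJ)\le CH$, we obtain $\mathbb E\operatorname{pen}_B(\beta)\le CH$. Some skeleton in the list attains this bound.

**Part (c).** Fix $\beta\in T$. Write $d=d(T)$ and $s=\operatorname{cost}(\beta)$, and take $\kappa=s/\{4(d+1)\}$. Call a free component of $\mathcal E_\kappa$ *active* if it meets $\operatorname{supp}\beta$. Let $q$ be the number of active components, and let $\beta^{\mathcal C}$ be $\beta$ restricted to $\mathcal C$ and extended by zero.

Let $F$ consist of the equations outside $\mathcal E_\kappa$ whose coordinates all lie in active or rigid components. On the solution space of $\mathcal E_\kappa$, these equations depend on only $q$ parameters. Hence
$$\pi(F)+\operatorname{rank}\mathcal E_\kappa=\pi(F\cup\mathcal E_\kappa)\le\operatorname{rank}(F\cup\mathcal E_\kappa)\le\operatorname{rank}\mathcal E_\kappa+q .$$
The total weight of $F$ is therefore at most $\kappa q$.

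Suppose an equation is violated by $\beta^{\mathcal C}$ but satisfied by $\beta$. Then it joins $\mathcal C$ to another component, and $\beta$ is nonzero at both of its coordinates. Such an equation belongs to $F$. Each equation is violated by at most two of the $\beta^{\mathcal C}$, so
$$\sum_{\mathcal C\text{ active}}u(\beta^{\mathcal C})\le2u(\beta)+2\kappa q\le2rs+2\kappa q .$$

If $q\ge4r(d+1)$, the average of $u(\beta^{\mathcal C})$ is at most $s/(d+1)$. The $d+1$ cheapest of these vectors then span a subspace whose members have cost at most $s$ and support inside $\operatorname{supp}\beta$. This subspace has dimension $d+1$ and lies in $T$, which is a contradiction. Hence $q<4r(d+1)$.

Now draw a skeleton of the second kind for this $\kappa$. It has $|B|=D$ and $\sum_{e\in B}\exp(1-\ell_e)\le1$. The vector $\beta$ violates at most $q$ of the added coordinate equations. If $s>0$, the expected number of violated equations from $\mathcal E_\kappa$ is at most $u(\beta)/\kappa\le4r(d+1)$. If $s=0$, there are none. So some skeleton has at most $8r(d+1)$ violated equations, and part (c) follows. ∎

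### A.4 Proof of Theorem 3

The lower bound was proved in A.2. Put $\hat Q=X^\top X/N$ and $\zeta=X^\top\epsilon/N$.

**Concentration.** We can choose $C_0=C_0(b)$ so that, with probability at least $1-1/D$, the following hold for all $(B,V)$, with $U=U_{B,V}$ and $a=\operatorname{pen}(B,V)$:
$$|\langle\Delta',(\hat Q-Q)\Delta\rangle|\le\eta(a)\|\Delta\|\|\Delta'\|\quad(\Delta,\Delta'\in U),\qquad\|P_U\zeta\|^2\le C_0\sigma^2a/N. \tag{12}$$

To see this, let $\Delta$ be a matrix of unit norm. By its singular value decomposition, $\|\Delta^\top x_i\|^2$ is a convex combination of squared sub-Gaussian variables. It is thus sub-exponential, with norm at most a constant times $b^2$. Apply Bernstein's inequality on a $1/4$-net of the unit sphere of $U$, which has at most $9^{a+1}$ points. This gives the first bound, with $a$ in place of $\bar a$, except with probability $\exp(-a)$. The same argument on $\mathbb R^p$ gives the bound with $p+\log 3D$ for all $U$ at once, except with probability $1/(3D)$.

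Given $\epsilon$, with rows $\epsilon_i$, the variable $\langle\zeta,\Delta\rangle=N^{-1}\sum_ix_i^\top\Delta\epsilon_i$ is sub-Gaussian with variance proxy at most $b^2\sigma^2\|\Delta\|^2/N$. So (8) gives the second bound, except with probability $\exp(-a)$. A union bound using (7) completes the argument. We work on the event (12) from now on.

**The iteration.** Fix a skeleton with $\operatorname{pen}_B(\beta^0)=\operatorname{pen}(\beta^0)=:\Phi$. Set $A=512/\mu^2$ and $a^*=71A\Phi$. For $C'$ large enough, the sample size condition gives $\eta(a^*)\le\mu/2$. It follows that $\eta(a)\le1+a/a^*$ for every $a$.

With $\Delta_t=\beta_t-\beta^0$, we prove by induction that
$$\|\Delta_t\|^2\le A\lambda_t\Phi,\qquad\operatorname{pen}_B(\beta_t)\le35A\Phi. \tag{13}$$
This holds at $t=0$. Assume it at $t$, and write $\lambda=\lambda_t$ and $a=\operatorname{pen}_B(\beta_{t+1})$. Let $S=S_V$, where $V$ is the union of the violated sets of $\beta^0$ and $\beta_{t+1}$. Then $\operatorname{pen}(B,V)\le a+\Phi$. Put $\bar z=P_Sz_t$, so that
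$$\bar z-\beta^0=P_S\{(I-\hat Q)\Delta_t+\zeta\}.$$
Compare $\beta_{t+1}$ in the minimization of Lemma 1 first with $\beta^0$ and then with $\bar z$. Pythagoras' theorem and $\Phi\ge1$ give
$$\lambda a\le\|\bar z-\beta^0\|^2+2\lambda\Phi,\qquad\|\bar z-\beta_{t+1}\|^2\le2\lambda\Phi. \tag{14}$$

We first bound $a$. The Cauchy–Schwarz inequality for the form $\hat Q$, together with (12), gives
$$\|P_S\hat Q\Delta_t\|^2\le\{1+\eta(a+\Phi)\}\{1+\eta(35A\Phi)\}\|\Delta_t\|^2\le2\Big(2+\frac{a+\Phi}{a^*}\Big)\|\Delta_t\|^2 .$$
Therefore
$$\|\bar z-\beta^0\|^2\le\Big\{15+\frac{6(a+\Phi)}{a^*}\Big\}A\lambda\Phi+\frac{3C_0\sigma^2(a+\Phi)}N\le15A\lambda\Phi+\frac{\lambda(a+\Phi)}2 .$$
With (14), this yields $a\le(30A+5)\Phi\le35A\Phi$.

The union of the violated sets of $\beta^0$, $\beta_t$ and $\beta_{t+1}$ now has penalty at most $a^*$. So (12) and the choice of $\lambda_\infty$ give
$$\|P_S(I-\hat Q)\Delta_t\|\le(1-\mu/2)\|\Delta_t\|,\qquad\|P_S\zeta\|\le\frac\mu{16}\sqrt{A\lambda\Phi}.$$
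Also $\sqrt{2\lambda\Phi}=(\mu/16)\sqrt{A\lambda\Phi}$. By (14) and the triangle inequality,
$$\|\Delta_{t+1}\|\le(1-3\mu/8)\sqrt{A\lambda\Phi}.$$
This proves (13) at $t+1$.

**Selection.** The output for this skeleton is kept, and it satisfies (13) with $\lambda_t=\lambda_\infty$. Consider any kept output, with error $\Delta$ and penalty $a$. Its selection criterion minus $\|\epsilon\|^2/N$ equals
$$\langle\Delta,\hat Q\Delta\rangle-2\langle\zeta,\Delta\rangle+\lambda_\infty a .$$
By (12), this is at least $\mu\|\Delta\|^2/4$. For the output just analysed, it is at most $73A\lambda_\infty\Phi$. Hence $\|\tilde\beta-\beta^0\|^2\le292A\lambda_\infty\Phi/\mu$, as required. ∎

### A.5 Encoding computation with a non-pairwise template

Fix a non-pairwise template $R\in\Gamma$. We use only constraints of type $R$. A constraint is *hard* if its weight is $s+1$, so that it holds throughout $T(s)$. It is *soft* if its weight is 1.

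Introduce a base coordinate $o$. If $R$ does not contain the all-ones vector, the hard constraint $R(o,\dots,o)$ forces $o=0$, and we put $W=\{0\}$. Otherwise all constraints are invariant under adding a constant to every coordinate, and we let $W$ be the line of constant vectors in $\mathbb R^D$. In both cases,
$$T(s)=W+\{\beta\in T(s):\beta_o=0\}.$$
We describe the second set, so $o=0$ below.

**Lemma 2.** *The equation $v=0$ can be expressed by a single constraint. The equation $v_1+v_2=v_3$ can be expressed by three constraints and $O(1)$ new coordinates, each of which is forced to be a fixed linear function of $v_1$ and $v_2$.*

*Proof.* Some coordinate vector lies outside $R$. Placing $v$ in that position and $o$ elsewhere expresses $v=0$.

The space $R^\perp$ is spanned by its nonzero vectors of minimal support. Since $R$ is not pairwise, one of these has a support $I_0$ of size at least three. Relabel so that $1,2,3\in I_0$. By minimality, the coordinate functionals indexed by $I_0\setminus\{3\}$ are independent on $R$. Extend them by further coordinate functionals to a basis of the dual of $R$, indexed by $I_1$. Note that $3\notin I_1$.

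Place $o$ in the positions $I_1\setminus\{1,2\}$, and place new coordinates in the positions outside $I_1\cup\{3\}$. The resulting constraint $G(x_1,x_2,x_3)$ says exactly that $x_3=\alpha x_1+\alpha'x_2$, with $\alpha\alpha'\ne0$. It also determines the new coordinates as linear functions of $x_1$ and $x_2$.

With new coordinates $a$ and $a'$, impose
$$G(a,o,v_1),\qquad G(o,a',v_2),\qquad G(a,a',v_3).$$
These say that $v_1=\alpha a$, $v_2=\alpha'a'$ and $v_3=v_1+v_2$. ∎

Hard constraints can therefore carry out any program of additions and subtractions, and can equate computed values. Each step uses $O(1)$ coordinates, and every coordinate is determined by the inputs. Multiplication by an $L$-bit integer takes $O(L)$ steps.

To *amplify* a computed value, double it $L$ times. The coordinates created in this way equal that value times a fixed vector of norm at least $2^L$. For different amplified values, these vectors have disjoint supports and the same norm.

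**Lemma 3.** *Let $\psi$ be a 3-CNF formula with $n$ variables and $m'$ clauses, in which every variable occurs and no clause repeats a variable. Suppose $k=n+2m'\ge4$, and let $I\subseteq\{1,\dots,n\}$. One can construct in polynomial time a structure with $2k\le D\le Ck^3$, and orthonormal vectors $(f_i)_{i\in I}$, such that*
$$T(k)=W+\Big(\{0\}\cup\bigcup_{z\text{ satisfies }\psi}\mathbb R\beta(z)\Big),\qquad\Big\|\beta(z)-\sum_{i\in I}(2z_i-1)f_i\Big\|\le2^{-k/2}.$$

*Proof.* **Step 1: one linear equation.** For each clause, add two Boolean variables $z'$ and $z''$, and require that the sum of its literals equal $1+z'+2z''$. Each satisfying assignment extends uniquely to a solution in $\{0,1\}^k$, and no other assignment extends.

Multiply the $j$th equation by $16^j$ and add. Since each residual lies in $[-4,2]$, we obtain an equivalent single equation
$$\sum_{i=1}^k\gamma_iz_i=\gamma_0 .$$
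The coefficients $\gamma_1,\dots,\gamma_k$ are nonzero integers, and $\gamma_*=\sum_{i=0}^k|\gamma_i|\le2^{O(k)}$.

**Step 2: subset sum.** Put $M=2^{k+2}k\gamma_*$. Define $2k$ distinct integer nodes and a target by
$$a_{i,0}=M3^i,\qquad a_{i,1}=M3^i+\gamma_i,\qquad t_*=M\sum_{i=1}^k3^i+\gamma_0 .$$
Because $M>\gamma_*$ and base-3 expansions are unique, a set of nodes sums to $t_*$ exactly when it has the form $\{a_{i,z_i}:1\le i\le k\}$ for a solution $z$.

**Step 3: sparse vectors.** Introduce an input $v_a$ for each node $a$, with the soft constraint $v_a=0$. Compute the moments $m_j=\sum_av_aa^j$ for $0\le j\le k$. Impose the hard constraints
$$m_0=\dots=m_{k-2}=0,\qquad m_k=t_*m_{k-1}.$$
Take the budget $s=k$. By the Vandermonde determinant, a nonzero solution within budget has a support $S$ of size exactly $k$. The first $k-1$ equations then determine it up to a scalar $t\ne0$:
$$v_a=t\prod_{a'\in S\setminus\{a\}}(a-a')^{-1}\qquad(a\in S).$$
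The divided differences of $x^{k-1}$ and $x^k$ over $S$ give $m_{k-1}=t$ and $m_k=t\sum_{a\in S}a$. The last constraint thus holds exactly when $S$ sums to $t_*$. So the solutions form one line for each satisfying assignment.

**Step 4: reading out the assignment.** For $i\in I$, compute
$$h_i=\nu_i(v_{a_{i,1}}-v_{a_{i,0}}),\qquad\nu_i=\prod_{j\ne i}(3^i-3^j).$$
Normalize $t=M^{k-1}$. For $j\ne i$,
$$a_{i,z_i}-a_{j,z_j}=M(3^i-3^j)(1+\delta_{ij}),\qquad|\delta_{ij}|\le\gamma_*/M .$$
Since $k\gamma_*/M=2^{-k-2}$, we get $|h_i-(2z_i-1)|\le2^{-k}$.

The nodes have $O(k)$ bits and the $\nu_i$ have $O(k^2)$ bits, so the program has $O(k^3)$ steps. At this normalization $|v_a|\le2$, and the vector of all coordinates introduced so far has norm at most $2^{O(k^2)}$.

Amplify each $h_i$ by $L=O(k^2)$ doublings, which adds $O(k^3)$ coordinates. Let $f_i$ be the normalized amplification vectors, and divide the solution by their common norm to obtain $\beta(z)$. For $L$ large enough, $\beta(z)$ is within $2^{-k}$ of $\sum_{i\in I}h_if_i$. The total error is at most $(\sqrt k+1)2^{-k}\le2^{-k/2}$. ∎

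In the reductions below, the vectors $f_i$ and all Gaussian samples are generated to polynomially many bits. The resulting errors can be made smaller than $2^{-k}$, or any other prescribed quantity of polynomial bit length, and we omit them.

### A.6 Proof of Theorem 1(b)

We use a standard consequence of ETH. There is $\delta>0$ such that no randomized algorithm finds, in time $2^{\delta k}\operatorname{poly}(k)$, the solution of every uniquely satisfiable 3-CNF formula with $k=n+2m'$. This follows from two published results. A $2^{\varepsilon n}$-time algorithm for Unique 3-SAT for every $\varepsilon>0$ would refute ETH [25]. The sparsification lemma [26] writes the solution set of a 3-CNF formula as a union of the solution sets of $2^{\varepsilon n}$ formulas with $O_\varepsilon(n)$ clauses.

Given a uniquely satisfiable formula, remove tautological clauses and repeated literals. Every variable still occurs, by uniqueness. Apply Lemma 3 with $I=\{1,\dots,n\}$. Then $T(k)=W+\mathbb R\beta(z)$ is a subspace of dimension at most two, so $\mathcal R(T(k))\le2$.

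Suppose a polynomial-time estimator has worst-case risk below $cD^{1/3}$ on all these instances with $k$ large. Since $D\le Ck^3$, this risk is at most $\varepsilon k$, where $\varepsilon<1$ is a constant multiple of $c$.

Take $\beta^0=\varepsilon^{1/4}\beta(z)$, so that $\|\beta^0\|^2\le3\sqrt\varepsilon\,k$. Under $y\sim \mathcal N(\beta^0,I)$, Markov's inequality shows that the event
$$\mathcal A=\{\|\hat\beta-\beta^0\|^2\le2\varepsilon k\}$$
has probability at least $1/2$. On $\mathcal A$, for large $k$, the estimate is within $2\sqrt{\varepsilon k}$ of $\varepsilon^{1/4}\sum_i(2z_i-1)f_i$. So the signs of $\langle\hat\beta,f_i\rangle$ give $z$ with at most $4\sqrt\varepsilon\,k$ errors.

We cannot sample from $\mathcal N(\beta^0,I)$ without knowing $z$. Instead, we run the estimator on pure noise $y\sim \mathcal N(0,I)$. The likelihood ratio between the two distributions has second moment $\exp\|\beta^0\|^2$ under pure noise. By the Cauchy–Schwarz inequality,
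$$\mathbb P_0(\mathcal A)\ge\mathbb P_{\beta^0}(\mathcal A)^2\exp(-\|\beta^0\|^2)\ge\tfrac14\exp(-3\sqrt\varepsilon\,k).$$

Repeat this experiment $O(\exp(3\sqrt\varepsilon\,k))$ times. After each run, test all assignments within Hamming distance $4\sqrt\varepsilon\,k$ of the estimated signs. This finds $z$ with probability at least $2/3$. The running time is
$$\exp\big[\{3\sqrt\varepsilon+h(4\sqrt\varepsilon)\}k\big]\operatorname{poly}(k),$$
where $h$ is the binary entropy function in nats. For sufficiently small $c$, this is at most $2^{\delta k}\operatorname{poly}(k)$, a contradiction. ∎

### A.7 Proof of Theorem 4

**Part (a).** One-way functions yield a pseudorandom generator that stretches its seed by one bit [27]. By iterating it, we obtain for every fixed integer $a$ a generator with seed length $j$, output length $n_0=j^a$, and circuits of size at most $n_0j^{C_1}$. The constant $C_1$ does not depend on $a$.

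Write such a circuit as a 3-CNF formula with one variable per wire, adding dummy gates if necessary so that every variable occurs. The satisfying assignments correspond to the $2^j$ seeds. Apply Lemma 3, with $I$ the set of output wires. Then
$$j^a\le D\le Cj^{3(a+C_1)},$$
and (9) gives $\mathcal R(T(k))\le Cj$.

Given a string $\omega\in\{\pm1\}^I$, form $y=\sum_i\omega_if_i+g$ with $g$ standard Gaussian, and run the estimator. Let $\hat\omega_i$ be $\langle\hat\beta,f_i\rangle$ clipped to $[-1,1]$. The loss
$$\mathcal L=\frac1{n_0}\sum_i(\hat\omega_i-\omega_i)^2$$
is efficiently computable and lies in $[0,4]$.

If $\omega$ is uniform, then $\mathbb E\mathcal L\ge c_1$, where $c_1>0$ is the Bayes risk for one random sign in standard Gaussian noise. If $\omega$ comes from the generator, Lemma 3 shows that $y$ is within total variation $2^{-k/2}$ of an observation with signal $\beta(z)\in T(k)$. A worst-case risk of at most $c_1n_0/2$ would then give $\mathbb E\mathcal L\le c_1/2+o(1)$. Accepting with probability $\mathcal L/4$ would distinguish the two distributions of $\omega$.

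The risk therefore exceeds $c_1n_0/2$ for all large $j$. Choosing $a$ large makes $Cj\le D^\varepsilon$ and $c_1n_0/2\ge D^{1/3-\varepsilon}$ for all large $j$.

**Part (b).** Use inputs $\theta_1,\dots,\theta_{p'}$ with soft constraints $\theta_j=0$. Compute $A\theta$ by hard constraints, and amplify each entry by $L$ doublings. Here we give the hard constraints weight $p'+1$. For $s'\le p'$, the class $T(s')$ is $W$ plus a linear image of the $s'$-sparse vectors, so (9) gives $\mathcal R(T(s'))\le Cs'\log 3p'$.

To cover $s'>p'$ as well, increase the weight of the hard constraints to the number $D$ of coordinates, which exceeds $p'$. For $s'<D$, the description of $T(s')$ is then unchanged. For $s'\ge D$, the trivial bound $\mathcal R(T(s'))\le D\le s'$ applies.

After division by the common norm of the amplification vectors, the signal associated with $\theta$ is
$$\sum_i(A\theta)_if_i+v,$$
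where $v$ is orthogonal to all the $f_i$. For $\|\theta\|\le M_0$, we have $\|v\|\le2^{-L}M_1$, where $M_1$ has polynomial bit length and does not depend on $L$.

Given an observation from $\mathcal N(A\theta,I)$, place it along the $f_i$ and add independent standard Gaussian noise in their orthogonal complement. The result is within total variation $\|v\|$ of an observation from model (2) with a signal in $T(s)$.

Run the estimator, and project $(\langle\hat\beta,f_i\rangle)_i$ onto the ball of radius $M_0\|A\|$, which contains $A\theta$. The resulting risk is at most $\rho+4M_0^2\|A\|^2\|v\|$. A polynomially large $L$ makes the second term at most 1. ∎
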